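\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{\bf Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Stability of neutral conservative germs]{Stability of neutral conservative germs of algebraic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every elliptic periodic orbit with irrational rotation number of an algebraic area-preserving map, or of the standard map, is Lyapunov stable. No arithmetic or twist condition is assumed. The method also shows that the Brjuno condition is necessary for the linearization of area-preserving complex H\'enon maps, and that for almost every frequency vector Herman's conjecture on invariant tori holds for all algebraic Hamiltonians.
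\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

An irrational number $\alpha$ is a {\it Brjuno number} if the denominators $q_n$ of its continued fraction approximations satisfy
\[
\sum_{n\geq 0} q_n^{-1}\log q_{n+1}<\infty .
\]
In this case all holomorphic germs of $(\C,0)$ with multiplier $\lambda=e^{2\pi i\alpha}$ are linearizable \cite{Brj}, so the fixed point lies in arbitrarily small invariant disks. For the other irrational numbers linearization fails, even for the simplest maps. Yoccoz \cite{Y} proved this for quadratic polynomials, and Dudko, Luo and Zhang \cite{DLZ} have recently extended it to every degree. The invariant disks are then replaced by the hedgehogs of P\'erez-Marco \cite{PM1}. Firsova, Lyubich, Radu and Tanase \cite{FLRT} constructed hedgehogs for germs of $(\C^2,0)$ with one neutral and one contracting eigenvalue, and it was shown in \cite{LRT} that the dynamics on the center manifold is conjugate to that of a germ of $(\C,0)$.

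These results cover the neutral periodic points of dissipative H\'enon maps. They leave out the conservative case, in which both eigenvalues are neutral and the dimension cannot be reduced. For real maps this is Birkhoff's stability problem \cite{Bi}: is an elliptic fixed point of an area-preserving map, with irrational rotation number, surrounded by small invariant domains? For analytic maps the answer is positive if some Birkhoff invariant is non-zero, by Moser's twist theorem \cite{M2}. It is also positive if the rotation number is a Brjuno number, by a theorem of R\"ussmann \cite{R2}. In general it is negative. Unstable examples with Liouville rotation numbers were constructed by Anosov and Katok \cite{AK} in the smooth category, and by Berger \cite{Be} in the analytic one.

In this paper we show that no such example is algebraic. This is the opposite of what happens in one complex variable, where all non-linear polynomials are unstable once the Brjuno condition fails.

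A fixed point of a real analytic germ $f$ of $(\R^2,0)$ is {\it irrationally elliptic} if the eigenvalues of $Df_0$ are $e^{\pm2\pi i\alpha}$ with $\alpha\in\R\setminus\Q$. We call it {\it stable} if it has a basis of neighborhoods formed by invariant Jordan domains. An analytic germ is {\it algebraic} if each of its components $g$ satisfies a non-trivial polynomial equation $P(z,g(z))=0$. The coefficients of $P$ are arbitrary real numbers.

We will work with a larger class. We say that a real analytic germ $g$ at $0\in\R^m$ is {\it finitely presented} if $g=G(s_0,\cdot)$, where $G(s,z)=\sum_\nu G_\nu(s)z^\nu$ is real analytic near some point $(s_0,0)\in\R^N\times\R^m$, and each $G_\nu$ is a quotient of two polynomials with integer coefficients whose denominator does not vanish at $s_0$. All algebraic germs are finitely presented, and so are the germs built from them with exponential and trigonometric functions (Proposition \ref{prop:examples}).

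\begin{thmx}\label{thm:A}
Let $f$ be a germ of diffeomorphism of $(\R^2,0)$ which preserves an area form. Suppose that $f$ and the area form are algebraic or, more generally, finitely presented. If the origin is irrationally elliptic, then it is stable.
\end{thmx}

Theorem \ref{thm:A} applies to all irrationally elliptic periodic orbits, of any period and for all values of the parameters, of the following systems:
\begin{itemize}
\item[a)] area-preserving polynomial or rational maps of the plane, such as the conservative H\'enon maps;
\item[b)] the standard map $(\theta,r)\mapsto(\theta+r+k\sin\theta,\,r+k\sin\theta)$;
\item[c)] billiards in convex tables bounded by non-singular algebraic curves;
\item[d)] automorphisms of real algebraic surfaces which preserve an algebraic area form.
\end{itemize}

The first new ingredient is that a multiplier which violates the Brjuno condition is a transcendental number. It can therefore be moved without disturbing any algebraic relation among the Taylor coefficients of the map. In particular, if all Birkhoff invariants vanish, they continue to vanish while the rotation number varies. As in the construction of hedgehogs, we then study the nearby maps with rational rotation number. The second ingredient is that these maps must have curves of periodic points, and in the real case must have finite order. The complex part of this argument gives the following form of Yoccoz's theorem.

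\begin{thmx}\label{thm:B}
Let $f$ be a polynomial automorphism of $\C^2$ of dynamical degree at least $2$, whose Jacobian is a root of unity. Let $p$ be a periodic point of period $k$. If $f^k$ is formally linearizable at $p$, then the eigenvalues of $Df^k_p$ are algebraic numbers.

In particular, if one eigenvalue is $e^{2\pi i\alpha}$, where $\alpha\in\R\setminus\Q$ is not a Brjuno number, then $f^k$ is not linearizable at $p$, even formally.
\end{thmx}

In higher dimensions one looks for invariant tori instead of invariant domains. Consider a real analytic Hamiltonian on $(\R^{2n},0)$ of the form
\begin{equation}\label{eq:H}
H(x,y)=\sum_{j=1}^n\omega_jI_j+\bigO(|(x,y)|^3),\qquad I_j=\tfrac12(x_j^2+y_j^2).
\end{equation}
The vector $\omega$ is {\it Diophantine} if there exist $\kappa_0,\tau_0>0$ such that
\begin{equation}\label{eq:Dio}
|\langle k,\omega\rangle|\geq\kappa_0|k|^{-\tau_0}\quad\mbox{for all}\ k\in\Z^n\setminus\{0\}.
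\end{equation}
Herman's conjecture \cite{H}, in its version for flows, states that every neighborhood of the origin then contains a set of positive measure of invariant tori. It is known for $n=2$ \cite{R1}, and when the Birkhoff normal form is non-degenerate; see Eliasson, Fayad and Krikorian \cite{EFK}. A general proof is announced in the preprint \cite{Ga}, which we do not use. The later papers \cite{FK, BF} treat the problem as open.

\begin{thmx}\label{thm:C}
Let $\omega\in\R^n$ be a Diophantine vector such that $\omega_2/\omega_1,\ldots,\omega_n/\omega_1$ are algebraically independent over $\Q$. Let $H$ be any algebraic, or finitely presented, Hamiltonian of the form \eqref{eq:H}. The union of the invariant analytic Lagrangian tori of $H$ on which the flow is quasi-periodic has Lebesgue density one at the origin.
\end{thmx}

The hypothesis holds for almost every $\omega$, and the exceptional set does not depend on $H$. Theorem \ref{thm:C} does not settle the conjecture for the remaining Diophantine vectors, nor for arbitrary analytic Hamiltonians. We also do not know whether the algebraic eigenvalues allowed by Theorem \ref{thm:B} actually occur.

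\section{Deformations of finitely presented germs}\label{sec:deform}

We first check that the examples from the introduction belong to our class.

\begin{prop}\label{prop:examples}
The class of finitely presented germs is closed under sums, products, compositions, integration with respect to a variable, and the inverse and implicit function theorems. It contains $e^z$, $\sin z$, $\cos z$ and all algebraic germs.
\end{prop}
\begin{proof}
A polynomial is presented by taking its coefficients as parameters. The functions $e^z$, $\sin z$ and $\cos z$ need no parameters. Finitely many presentations can be put over a common parameter space by taking the product. If $g(0)=0$, we may assume $G(s,0)\equiv0$ by subtracting the constant term. Each of the operations listed can then be performed on the families, and gives an analytic family. The new Taylor coefficients are polynomials over $\Q$ in the old ones and, for the last two operations, in the inverse of a Jacobian determinant which does not vanish at $s_0$.

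Let $g$ be algebraic. By the Artin--Mazur theorem \cite[Theorem 8.4.4]{BCR}, $g-g(0)$ is a component of the solution $w(z)$, $w(0)=0$, of a polynomial system $P(z,w)=0$ with $\det\partial_wP(0,0)\neq0$. Hence $g$ is finitely presented.
\end{proof}

\begin{lemma}[\textbf{Deformation lemma}]\label{lemma:deform}
Let $K\subset\C$ be a finitely generated field and let $u_1,\ldots,u_r\in K$ be algebraically independent over $\Q$. There exists a ring homomorphism $\iota$ from $K$ to the ring of germs of holomorphic functions of $t\in\C^r$ at $u=(u_1,\ldots,u_r)$ such that
\[
\iota(u_j)=t_j\quad\mbox{and}\quad \iota(a)(u)=a\ \ \mbox{for all}\ a\in K.
\]
If $K\subset\R$, the germs $\iota(a)$ are real for real $t$.
\end{lemma}
\begin{proof}
Complete $u$ to a transcendence basis $(u,v)$ of $K$. Write $K=\Q(u,v)[\theta]$, and let $P(u,v;X)$ be the minimal polynomial of $\theta$. For a rational function $R$ over $\Q$, put $\iota(R(u,v))=R(t,v)$. This is holomorphic near $t=u$, since no non-zero polynomial over $\Q$ vanishes at $(u,v)$. The root $\theta$ is simple, so it extends to a holomorphic root $\theta(t)$ of $P(t,v;X)$, which is real when the data are real. Set $\iota(\theta)=\theta(t)$.
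\end{proof}

Suppose that $g=G(s_0,\cdot)$ is finitely presented and that $K\subset\R$ contains the coordinates of $s_0$. Then $K$ contains all Taylor coefficients of $g$. Applying $\iota$ to them gives the Taylor series of
\begin{equation}\label{eq:gt}
g_t(z)=G\big(\iota(s_0)(t),z\big),
\end{equation}
which is analytic in $(t,z)$ near $(u,0)$. Every polynomial relation over $\Q$ among the coefficients of $g$ is inherited by $g_t$. We extend $\iota$ to $K[i]$ by $\iota(i)=i$.

Formal linearizability can be expressed by such relations. Let $L=\diag(\lambda,\lambda^{-1})$, where $\lambda$ belongs to a field of characteristic zero and is not a root of unity, and let $\Lambda=\diag(1,-1)$. For a formal map $\Phi=(\Phi^+,\Phi^-)$, denote by $\Phi^\pm_{ij}$ the coefficient of $x^iy^j$ in $\Phi^\pm$. This coefficient is {\it resonant} if $i-j=\pm1$, with the same sign. We say that $\Phi$ is {\it normalized} if it is tangent to the identity and its resonant coefficients of degree at least $2$ vanish. Terms of degree at least $k$ in the space variables are denoted by $\bigO(k)$.

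\begin{lemma}\label{lemma:normalized}
If a formal map $F=L+\bigO(2)$ is formally linearizable, then there is a unique normalized $\Phi$ with $F\circ\Phi=\Phi\circ L$. Its non-resonant coefficients are given recursively by
\begin{equation}\label{eq:recF}
(\lambda^{i-j}-\lambda^{\pm1})\,\Phi^\pm_{ij}=\big((F-L)\circ\Phi\big)^\pm_{ij}.
\end{equation}
Likewise, a formally linearizable vector field $Y=\Lambda+\bigO(2)$ has a unique normalized linearization, given by
\begin{equation}\label{eq:recY}
(i-j\mp1)\,\Phi^\pm_{ij}=\big((Y-\Lambda)\circ\Phi\big)^\pm_{ij}.
\end{equation}
\end{lemma}
\begin{proof}
Take a linearization $\Psi$ tangent to the identity, and let $C$ be the sum of its resonant terms. The maps $C$ and $C^{-1}$ commute with all matrices $\diag(s,s^{-1})$. Hence $\Psi\circ C^{-1}$ is again a linearization. Composition with $C^{-1}$ on the right preserves the grading by $i-j$, so the resonant part of $\Psi\circ C^{-1}$ is the identity. Equations \eqref{eq:recF} and \eqref{eq:recY} are the conjugacy equations. Their right-hand sides involve only coefficients of $\Phi$ of degree less than $i+j$, which gives uniqueness.
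\end{proof}

The divisors in \eqref{eq:recY} are integers. Thus any $\Q$-algebra which contains the coefficients of $Y$ also contains those of its normalized linearization.

\section{Resonant germs}\label{sec:resonant}

In this section we describe what happens when a family of formally linearizable area-preserving germs crosses a rational rotation number. The vector field of a Hamiltonian $H(x,y)$ is $X_H=H_y\,\partial_x-H_x\,\partial_y$. We need the one-variable case of the following theorem.

\begin{thm}[Duistermaat--van der Kallen \cite{DK}]\label{thm:DK}
Let $g$ be a complex Laurent polynomial. If the constant term of $g^k$ vanishes for all $k\geq1$, then $0$ is not in the convex hull of the exponents of $g$.
\end{thm}

For real homogeneous $P$, the next lemma is the known fact that a Hamiltonian center with a homogeneous non-linearity is not isochronous \cite{CD, GGMM}.

\begin{lemma}\label{lemma:face}
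Let $P(x,y)=\bigO(3)$ be a non-zero complex polynomial whose exponents $(i,j)$ lie on a line $ui+vj=\mathrm{const}$, with $u,v>0$. Suppose that the convex hull of these exponents contains a point $(m,m)$. Then the vector field of $H=xy+P$ is not formally linearizable.
\end{lemma}
\begin{proof}
Suppose that it is. Its linear part is $\Lambda$, so its time-$2\pi i$ map is formally the identity, and hence is the identity near $0$.

Fix a small $r>0$ and let $|h|\leq r^2/4$. By Rouch\'e's theorem, the part of the curve $H=h$ in $\{r/2<|x|<2r,\ |y|<r\}$ is a graph $y=y(x)$, and $|y(r)|\leq r/3$. The orbit of $(r,y(r))$ for the times $is$, $0\leq s\leq2\pi$, is a closed loop at distance $\bigO(r^2)$ from the orbit of the linear flow. It is therefore homotopic, within the graph, to the circle $|x|=r$. Since $\dot x=H_y$, the integral of $dx/H_y$ over this circle is $2\pi i$. By the residue theorem in the variable $y$,
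\[
1=\frac1{(2\pi i)^2}\oint_{|x|=r}\oint_{|y|=r}\frac{dy\,dx}{H-h}
=\sum_{k\geq0}\frac{(-1)^k}{(2\pi i)^2}\oint_{|x|=r}\oint_{|y|=r}\frac{P^k\,dy\,dx}{(xy-h)^{k+1}}.
\]
Only the monomials of $P^k$ which are powers of $xy$ contribute. There is at most one, namely $c_k(xy)^{km}$, where $c_k$ is the constant term of the $k$-th power of $g(\tau)=P(\tau,\tau^{-1})$. Here $c_k=0$ unless $km\in\Z$. Using $xy$ as a variable of integration, we obtain
\[
1=1+\sum_{k\geq1,\ km\in\Z}(-1)^k\binom{km}{k}c_k\,h^{k(m-1)}.
\]
As $m\geq3/2$, it follows that $c_k=0$ for all $k\geq1$. On the other hand, distinct monomials of $P$ give distinct exponents $i-j$ of $g$, and the convex hull of these exponents contains $0$. This contradicts Theorem \ref{thm:DK}.
\end{proof}

\begin{prop}\label{prop:resonance}
Let $F$ be a formal map of Jacobian $1$ fixing the origin, with coefficients in $\C[[\delta]]$ and linear part $L=\diag(\lambda,\lambda^{-1})$, where $\lambda=\zeta e^\delta$ and $\zeta^q=1$. Suppose that $F$ is linearizable over the field $\C((\delta))$, with normalized linearization $\Phi$. Let $g$ be the value of $F^q$ at $\delta=0$.
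\begin{itemize}
\item[a)] If $g=\mathrm{id}$, then the coefficients of $\Phi$ belong to $\C[[\delta]]$.
\item[b)] If $g\neq\mathrm{id}$, then the part of lowest degree of $g-\mathrm{id}$ is $X_Q$ for a homogeneous polynomial $Q$. Either all exponents $(i,j)$ of $Q$ satisfy $i>j$, or all satisfy $i<j$.
\item[c)] In both cases, the components of $g-\mathrm{id}$ generate an ideal of infinite codimension in $\C[[x,y]]$.
\end{itemize}
\end{prop}
\begin{proof}
We first embed $F^q$ in a formal flow. Modulo any power of $\delta$ and of the ideal $(x,y)$, composition with $F^q$ is a unipotent algebra automorphism. Its logarithm is therefore a derivation. This defines a formal vector field $X$ with coefficients in $\C[[\delta]]$ and linear part $q\delta\Lambda$, such that $\exp X=F^q$. Modulo the same ideals, the Jacobian of $\exp(sX)$ is a polynomial in $s$ which equals $1$ at the integers. Hence $X$ has zero divergence, and
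\[
X=X_H,\qquad H=q\delta\,xy+\bigO(3)\in\C[[\delta]][[x,y]].
\]
On each space of jets the logarithm is a $\delta$-adically convergent series, so it commutes with conjugation by $\Phi$. Thus $\Phi$ is also the normalized linearization of $Y=X/(q\delta)$.

If $g=\mathrm{id}$, then $X$ is divisible by $\delta$. So $Y$ has coefficients in $\C[[\delta]]$, and by \eqref{eq:recY} the same is true of $\Phi$. This proves a), and c) is clear in this case. From now on we assume $g\neq\mathrm{id}$.

We simplify $H$ degree by degree, starting in degree $3$. Write the coefficient of $x^iy^j$ as $h_{ij}+\delta c_{ij}(\delta)$, with $h_{ij}\in\C$. If $i\neq j$, the term $\delta c_{ij}x^iy^j$ is removed by composing $H$ with the time-one map of the Hamiltonian $c_{ij}x^iy^j/(q(i-j))$. This map has coefficients in $\C[[\delta]]$, and it changes no other term of degree at most $i+j$. In the limit we obtain symplectic coordinates over $\C[[\delta]]$, tangent to the original ones, in which
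\begin{equation}\label{eq:NF}
H=q\delta\,xy+\delta\sum_{i\geq2}c_i(\delta)(xy)^i+H_0(x,y),\qquad H_0=\bigO(3)\in\C[[x,y]].
\end{equation}
In these coordinates $g=\exp X_{H_0}$, so $H_0\neq0$. The part $Q$ of lowest degree of $H_0$ has not changed.

Let $\mathcal N$ be the Newton polygon of $H_0$, that is, the convex hull of the union of the quadrants $(i,j)+\R_{\geq0}^2$ over the exponents of $H_0$. We claim that no compact face of $\mathcal N$, whether a vertex or an edge, meets the diagonal.

Suppose that a compact face contains $(m,m)$, and let $P$ be the sum of the terms of $H_0$ on this face. Choose positive integers $u,v$ such that $u(i-1)+v(j-1)$ attains its minimum over $\mathcal N$ exactly on the face. The minimum is the integer $e=(u+v)(m-1)>0$. Substitute $\delta=\varepsilon^e$. The pullback of $Y$ by $(x,y)\mapsto(\varepsilon^ux,\varepsilon^vy)$ is the vector field of the Hamiltonian
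\[
\frac{H(\varepsilon^ux,\varepsilon^vy)}{q\,\varepsilon^{e+u+v}}.
\]
By \eqref{eq:NF}, this series has coefficients in $\C[[\varepsilon]]$ and equals $xy+P/q$ at $\varepsilon=0$. Its vector field is linearizable over $\C((\varepsilon))$, and therefore over $\C[[\varepsilon]]$, by \eqref{eq:recY}. Setting $\varepsilon=0$ contradicts Lemma \ref{lemma:face}. This proves the claim.

The convex hull of the exponents of $Q$ is a compact face of $\mathcal N$, which gives b). The diagonal must enter $\mathcal N$ at a point $(m,m)$ of an unbounded edge, say the vertical one. Then $m$ is the least exponent of $x$ in $H_0$. Since $2m\geq3$, the series $H_0$ is divisible by $x^2$. Hence both components of $X_{H_0}$, and both components of $g-\mathrm{id}$, are divisible by $x$. The codimension in c) does not depend on the coordinates, so c) follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

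On the real plane with coordinates $(z_1,z_2)$ we use the complex coordinates $x=z_1+iz_2$ and $y=z_1-iz_2$. The rotation $R_t$ of angle $2\pi t$ becomes $\diag(\lambda,\lambda^{-1})$ with $\lambda=e^{2\pi it}$. A holomorphic germ is real if it commutes with $\sigma(x,y)=(\bar y,\bar x)$.

The next statement contains no algebraic assumption. The effect of a resonance on the Birkhoff invariants was used by Gong \cite{Go} to produce divergent normal forms. The use of potential theory in a parameter to decide convergence follows P\'erez-Marco \cite{PM2}.

\begin{thm}\label{thm:family}
Let $f_t=R_t+\bigO(2)$ be a real analytic family of germs of Jacobian $1$, defined for $t$ near $\alpha\in\R$. There is an open interval $J$ containing $\alpha$ for which one of the following holds:
\begin{itemize}
\item[a)] $f_t$ is formally linearizable for only finitely many irrational $t\in J$;
\item[b)] $f_t$ is real analytically conjugate to $R_t$ for every $t\in J$.
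\end{itemize}
Case b) holds whenever the family has a formal linearization, tangent to the identity, whose coefficients are germs of holomorphic functions of $t$ at $\alpha$.
\end{thm}
\begin{proof}
Extend the family to a holomorphic family $F_t(x,y)$, for $t$ in a neighborhood of a closed disk $\overline D$ centered at $\alpha$. Let $\Phi$ be the normalized series whose non-resonant coefficients are defined by \eqref{eq:recF}. Its coefficients are meromorphic in $t$, with poles only at rational points. The same is true of the resonant coefficients $\beta_1,\beta_2,\ldots$ of $(F-L)\circ\Phi$. By Lemma \ref{lemma:normalized}, for irrational $t$ the germ $f_t$ is formally linearizable if and only if all $\beta_j(t)$ vanish. If some $\beta_j$ is not identically zero, we obtain a).

Assume now that all $\beta_j$ vanish identically. By Lemma \ref{lemma:normalized}, this is the case under the last hypothesis of the theorem. Then $\Phi$ linearizes the family over the field of meromorphic functions. We show that $\Phi$ has no poles and converges.

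Let $p/q$ be a rational parameter. We apply Proposition \ref{prop:resonance} with $\delta=2\pi i(t-p/q)$. Suppose that $g=F_{p/q}^q$ is not the identity, and write $Q=\sum Q_{ij}x^iy^j$. Since $g$ commutes with $\sigma$, so does $X_Q$, which means that $Q_{ji}=-\overline{Q_{ij}}$. The set of exponents of $Q$ is then symmetric with respect to the diagonal, contrary to part b) of the proposition. Hence $g=\mathrm{id}$, and by part a) the coefficients of $\Phi$ have no pole at $p/q$. They are therefore holomorphic near $\overline D$.

For $t\in\overline D\setminus\R$ and $k\neq0$ we have $|\lambda^k-1|\geq1-e^{-2\pi|\operatorname{Im}t|}$. So all divisors in \eqref{eq:recF} have modulus at least $\eta=c\,|\operatorname{Im}t|$, where $c>0$ is chosen so that $\eta\leq1$. By the Cauchy estimates, both components of $F_t-L$ are majorized by a series $M\sum_{k\geq2}((x+y)/\rho)^k$ independent of $t$. Let $\phi_n(t)$ be the sum of the moduli of all coefficients of $\Phi$ of degree $n$. Then $\phi_1=2$ and
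\[
\eta\,\phi_n\leq2M\sum_{k\geq2}\rho^{-k}\sum_{n_1+\cdots+n_k=n}\phi_{n_1}\cdots\phi_{n_k}\quad\mbox{for}\ n\geq2.
\]
By induction, $\phi_n\leq\eta^{1-n}a_n$, where $a(z)=\sum_{n\geq1}a_nz^n$ is the analytic solution of $a=2z+2M\sum_{k\geq2}(a/\rho)^k$. Thus there is a constant $C$ such that
\[
\log|\Phi^\pm_{ij}(t)|\leq(i+j)\Big(C+\log^+\frac1{|\operatorname{Im}t|}\Big)\quad\mbox{on}\ \partial D.
\]
The left-hand side is subharmonic near $\overline D$, and the right-hand side is integrable on $\partial D$. The Poisson inequality gives $|\Phi^\pm_{ij}|\leq C_1^{i+j}$ on the concentric disk of half the radius. Hence $\Phi$ converges there. For real irrational $t$ it commutes with $\sigma$, by uniqueness, and by continuity it does so for all real $t$. This proves b).
\end{proof}

We recall the two classical cases of stability.

\begin{thm}[Moser \cite{M2}, {\cite[\S34]{SM}}; R\"ussmann \cite{R2}]\label{thm:classical}
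Let $f$ be a real analytic area-preserving germ with an irrationally elliptic fixed point of rotation number $\alpha$. If $f$ is not formally linearizable, then the fixed point is stable. If $f$ is formally linearizable and $\alpha$ is a Brjuno number, then $f$ is analytically conjugate to a rotation.
\end{thm}

\begin{lemma}\label{lemma:Baker}
If $\alpha\in\R\setminus\Q$ and $\lambda=e^{2\pi i\alpha}$ is algebraic, then $\alpha$ is a Brjuno number.
\end{lemma}
\begin{proof}
The number $2\pi i(q\alpha-p)=q\log\lambda-2p\log(-1)$ is a non-zero linear form in the logarithms of two fixed algebraic numbers. By Baker's theorem \cite[Theorem 3.1]{Ba}, there is $C$ such that $|q\alpha-p|\geq q^{-C}$ for all integers $p$ and $q\geq2$. Hence $q_{n+1}\leq q_n^C$ for large $n$, and the Brjuno series converges.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:A}}]
Let $\rho\,dz_1\wedge dz_2$ be the invariant area form. In the coordinates $\big(\int_0^{z_1}\rho(s,z_2)\,ds,\,z_2\big)$ the map has Jacobian $1$. After a linear change of coordinates we also have $Df_0=R_\alpha$. By Proposition \ref{prop:examples}, $f$ is still finitely presented. By Theorem \ref{thm:classical} and Lemma \ref{lemma:Baker}, we may assume that $f$ is formally linearizable and that $e^{2\pi i\alpha}$ is transcendental.

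Let $K\subset\R$ be the field generated by the parameters of a presentation of $f$. It contains the transcendental number $u=\cos2\pi\alpha$. Lemma \ref{lemma:deform} and formula \eqref{eq:gt} give a real analytic family through $f$. The conditions of fixing the origin, of having Jacobian $1$, and of having a rotation as linear part are polynomial relations over $\Q$ among the Taylor coefficients, so they hold throughout the family. The parameter is the cosine of the angle of rotation. As $\sin2\pi\alpha\neq0$, we can reparametrize the family as $f_t=R_t+\bigO(2)$, with $f_\alpha=f$.

By \eqref{eq:recF}, the normalized linearization of $f$ has coefficients in $K[i]$. Its image under $\iota$ is a formal linearization of the family, whose coefficients are holomorphic germs at $\alpha$. By Theorem \ref{thm:family}, $f$ is real analytically conjugate to $R_\alpha$, so the origin is stable.
\end{proof}

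\begin{proof}[\textbf{Proof of Theorem \ref{thm:B}}]
Suppose that an eigenvalue is transcendental. Passing to an iterate, we may assume that $p$ is fixed and that the Jacobian is $1$, with eigenvalues $\lambda$ and $\lambda^{-1}$. By Friedland and Milnor \cite{FM}, we may also assume that $f$ is a composition of H\'enon maps $(z,w)\mapsto(p_j(z)-a_jw,z)$, with $\deg p_j\geq2$ and $a_j\neq0$. Every iterate of such a composition has finitely many fixed points \cite[Theorem 3.1]{FM}.

Choose an affine map $A$ with $A(0)=p$ such that $F=A^{-1}\circ f\circ A$ has linear part $\diag(\lambda,\lambda^{-1})$. Let $K$ be the field generated by the $a_j$ and the coefficients of the $p_j$ and of $A$. It contains the coefficients of $F$ and of its normalized linearization. There is an embedding of $K$ in $\C$ which sends $\lambda$ to a transcendental number of modulus one. It preserves all our hypotheses, so we may assume that $\lambda=e^{2\pi i\alpha}$ with $\alpha$ real.

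Apply Lemma \ref{lemma:deform} with $u=\lambda$ and write the parameter as $e^{2\pi it}$. For $t$ in a small disk around $\alpha$, we obtain a holomorphic family $F_t$ of maps of Jacobian $1$, each affinely conjugate to a composition of H\'enon maps of the same degrees as before. The image under $\iota$ of the normalized linearization linearizes this family. By \eqref{eq:recF}, its coefficients are meromorphic on the whole disk. Let $a/q$ be a rational point of the disk. By Proposition \ref{prop:resonance} c) and the local Nullstellensatz, the origin is a non-isolated fixed point of $F_{a/q}^q$. This is a contradiction.

The last assertion of the theorem follows from Lemma \ref{lemma:Baker}.
\end{proof}

Theorems \ref{thm:family} and \ref{thm:classical} also show that unstable analytic examples are isolated in any family along which the rotation number moves. In the family $e^{2\pi it}z+z^2$, on the contrary, the Cremer parameters are dense.

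\begin{cor}
Let $f_t=R_t+\bigO(2)$ be a real analytic family of germs of Jacobian $1$, parametrized by an open interval. Each compact subinterval contains only finitely many irrational $t$ for which the origin is not stable.
\end{cor}

\section{Invariant tori in higher dimensions}\label{sec:tori}

This section depends only on Section \ref{sec:deform}. For a non-resonant $\omega$, the Hamiltonian \eqref{eq:H} has a unique formal Birkhoff normal form $B(I)=\langle\omega,I\rangle+\bigO(|I|^2)$. Let $V\subset\R^n$ be the span of the Taylor coefficients of $\nabla B$. Note that $\omega\in V$. The difficulty in Herman's conjecture appears when $V\neq\R^n$. The normal form predicts that the frequencies of the tori lie in $V$, but only up to an error which is flat at the origin, and such an error could destroy the Diophantine condition. We use the deformation lemma to show that there is no error.

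We need the KAM theorem with the frequency as a parameter. The analytic dependence on the other parameters is due to Moser \cite{M3}, and the smooth dependence on the frequency to P\"oschel \cite{Po}; see \cite{BHT, BHS} for the combined statement. Analyticity at a fixed frequency is also the main tool of \cite{EFK}.

\begin{thm}[\textbf{KAM theorem with parameters}]\label{thm:KAM}
Let $\mathcal Q\subset\R^n$ be a closed cube and $W\subset\R^n$ a closed ball. Let $\langle w,I\rangle+\varepsilon P(\theta,I,w,\varepsilon)$ be real analytic near $\T^n\times\mathcal Q\times W\times\{0\}$. For $\kappa>0$ and $\tau>n$, put
\[
\mathcal D=\{\Omega\in W:\ |\langle k,\Omega\rangle|\geq\kappa|k|^{-\tau}\ \mbox{for all}\ k\in\Z^n\setminus\{0\}\}.
\]
There exist $\varepsilon_0>0$ and $C^\infty$ maps $w(\Omega,\xi,\varepsilon)\in\R^n$ and $Z(\theta,\Omega,\xi,\varepsilon)\in\T^n\times\R^n$, defined for $\theta\in\T^n$, $\Omega\in W$, $\xi\in\mathcal Q$ and $|\varepsilon|<\varepsilon_0$, such that:
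\begin{itemize}
\item[a)] $w=\Omega$ and $Z=(\theta,\xi)$ when $\varepsilon=0$.
\item[b)] For $\Omega\in\mathcal D$, both maps are real analytic in $\theta$ and $\varepsilon$.
\item[c)] For $\Omega\in\mathcal D$, the map $\theta\mapsto Z$ is a Lagrangian embedding which carries the flow $\dot\theta=\Omega$ to the Hamiltonian flow with parameters $w(\Omega,\xi,\varepsilon)$ and $\varepsilon$.
\end{itemize}
\end{thm}

Let $H$ be as in Theorem \ref{thm:C}. After multiplying $H$ by a constant, we may assume that $\omega_1,\ldots,\omega_n$ are algebraically independent. Let $K\subset\R$ be generated by the parameters of a presentation of $H$. The coefficients of $B$ are real, and they are universal polynomials over $\Q(i)$ in the coefficients of $H$ and the numbers $1/\langle k,\omega\rangle$. So they belong to $K$, and there is a matrix $\Gamma$ with entries in $K$ whose kernel is $V$.

Apply Lemma \ref{lemma:deform} with $u=\omega$. We obtain Hamiltonians $H_w=\langle w,I\rangle+\bigO(3)$ and matrices $\Gamma(w)$, analytic for $w$ in an open ball centered at $\omega$, with $H_\omega=H$ and $\Gamma(\omega)=\Gamma$. Let $W$ be a smaller closed ball with the same center. Denote by $B^N_w$ the Birkhoff polynomial of $H_w$ of degree $N$ in $I$. It is defined when $w$ has no resonance of order at most $2N$. The relation $\Gamma\,\nabla B=0$ gives
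\begin{equation}\label{eq:degenerate}
\Gamma(w)\,\nabla B^N_w\equiv0
\end{equation}
for $w$ near $\omega$. Clearing denominators and using analytic continuation, we see that \eqref{eq:degenerate} holds wherever $B_w^N$ is defined. In particular $\Gamma(w)w=0$. Differentiating this at $\omega$ in a direction $h$, we get
\begin{equation}\label{eq:DGamma}
(D\Gamma_\omega\,h)\,\omega=-\Gamma h.
\end{equation}

Choose $m\geq1$ such that the coefficients of $\nabla B$ of degree at most $m$ span $V$. With $\kappa_0,\tau_0$ as in \eqref{eq:Dio}, define $\mathcal D$ using $\kappa=\kappa_0/2$ and $\tau=\tau_0+m(n+1)$.

\begin{lemma}\label{lemma:flat}
A smooth function which vanishes on $\mathcal D$ near $\omega$ has zero Taylor series at $\omega$.
\end{lemma}
\begin{proof}
It suffices to show that $\omega$ is a density point of $\mathcal D$. The strip $|\langle k,\Omega\rangle|<\kappa|k|^{-\tau}$ meets the ball of radius $r$ around $\omega$ only if $r\geq\kappa|k|^{-\tau_0-1}$. It then occupies a proportion at most $C|k|^{-\tau-1}/r\leq C'|k|^{-n-1}$ of the ball. The sum of these bounds over the relevant $k$ tends to $0$ with $r$.
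\end{proof}

Fix a cube $\mathcal Q=[a,1]^n$ with $0<a<1$. In the action-angle coordinates $(\theta,I)$ of $z\in\R^{2n}$, the rescaled Hamiltonian $\varepsilon^{-2}H_w(\varepsilon z)$ has the form required by Theorem \ref{thm:KAM}. Let $w$ and $Z$ be the resulting maps, with $\varepsilon_0$ so small that $w$ stays in the domain of the family.

Fix $N$. For $w$ near any non-resonant vector, there is a symplectic change of coordinates, tangent to the identity and analytic in $w$, which brings $H_w$ to the form $B_w^N+\bigO(2N+1)$. After rescaling, it gives action-angle coordinates $(\tilde\theta,\tilde I)$ which depend analytically on $\varepsilon$ and agree with $(\theta,I)$ at $\varepsilon=0$. In these coordinates the velocity of $\tilde\theta$ is $\nabla B_w^N(\varepsilon^2\tilde I)+\bigO(\varepsilon^{2N-1})$. For $\Omega\in\mathcal D$, the mean of this velocity over the invariant torus is $\Omega$. Hence the smooth function
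\[
E_N(\Omega,\xi,\varepsilon)=\Omega-\int_{\T^n}\nabla B^N_{w(\Omega,\xi,\varepsilon)}\big(\varepsilon^2\,\tilde I\circ Z\big)\,d\theta,
\]
where $d\theta$ has total mass one, satisfies
\begin{equation}\label{eq:EN}
E_N(\Omega,\xi,\varepsilon)=\bigO(\varepsilon^{2N-1})\quad\mbox{as}\ \varepsilon\to0,\ \mbox{for each}\ \Omega\in\mathcal D\ \mbox{and}\ \xi\in\mathcal Q.
\end{equation}

\begin{lemma}\label{lemma:exact}
We have $\Gamma(w(\Omega,\xi,\varepsilon))\,\Omega=0$ for all $\Omega\in\mathcal D$, $\xi\in\mathcal Q$ and $|\varepsilon|<\varepsilon_0$.
\end{lemma}
\begin{proof}
Fix $\Omega$ and $\xi$. By \eqref{eq:degenerate}, $\Gamma(w)\Omega=\Gamma(w)E_N$ for small $\varepsilon$. By \eqref{eq:EN}, this is $\bigO(\varepsilon^{2N-1})$ for every $N$. But $\Gamma(w)\Omega$ is an analytic function of $\varepsilon$, so it vanishes identically.
\end{proof}

Let $\pi$ be the orthogonal projection onto $V$. By the implicit function theorem, the equation $\pi\,w(\Omega,\xi,\varepsilon)=\omega$ has a smooth solution $\Omega=\hat\Omega(\xi,\varepsilon)\in V$ for small $\varepsilon$, with $\hat\Omega(\xi,0)=\omega$. Put
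\[
h(\xi,\varepsilon)=w(\hat\Omega(\xi,\varepsilon),\xi,\varepsilon)-\omega\in V^\perp.
\]

\begin{lemma}\label{lemma:h}
If $\varepsilon$ is small and $\hat\Omega(\xi,\varepsilon)\in\mathcal D$, then $h(\xi,\varepsilon)=0$. Moreover $h=\bigO(\varepsilon^M)$ for every $M$.
\end{lemma}
\begin{proof}
Both $h$ and $\hat\Omega-\omega$ are $\bigO(\varepsilon)$, and $\Gamma\hat\Omega=0$. By \eqref{eq:DGamma},
\[
\Gamma(\omega+h)\,\hat\Omega=\big(\Gamma(\omega+h)-\Gamma\big)\hat\Omega=-\Gamma h+\bigO(|\varepsilon||h|).
\]
Since $\Gamma$ is injective on $V^\perp$, we get $|h|\leq C\,|\Gamma(\omega+h)\hat\Omega|$ for small $\varepsilon$. The first assertion now follows from Lemma \ref{lemma:exact}. By Lemmas \ref{lemma:flat} and \ref{lemma:exact}, the function $\Gamma(w(\Omega,\xi,\varepsilon))\Omega$ is $\bigO(|\Omega-\omega|^M)$ for every $M$, which gives the second assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:C}}]
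By Lemma \ref{lemma:h}, each $\xi$ with $\hat\Omega(\xi,\varepsilon)\in\mathcal D$ gives an invariant torus of the rescaled Hamiltonian $\varepsilon^{-2}H(\varepsilon z)$. We show that the measure of the set of the other $\xi\in\mathcal Q$ tends to $0$ with $\varepsilon$.

Take $N=m+1$. By \eqref{eq:EN} and Lemma \ref{lemma:flat}, the derivatives $\partial_\varepsilon^lE_N(\Omega,\xi,0)$, $0\leq l\leq2m$, are flat in $\Omega$ at $\omega$. Hence $E_N(\hat\Omega,\xi,\varepsilon)=\bigO(\varepsilon^{2m+1})$. Since $h$ is flat in $\varepsilon$, we obtain
\begin{equation}\label{eq:Omega}
\hat\Omega(\xi,\varepsilon)=\int_{\T^n}\nabla B^{m+1}_\omega\big(\varepsilon^2(\xi+\varepsilon S(\theta,\xi,\varepsilon))\big)\,d\theta+\varepsilon^{2m+1}T(\xi,\varepsilon),
\end{equation}
where $S$ and $T$ are smooth. The map $T$ takes values in $V$, because the other two terms do.

For $k\in\Z^n\setminus\{0\}$, consider the polynomial $p_k(\xi)=\langle k,\nabla B^{m+1}_\omega(\varepsilon^2\xi)\rangle$. It has degree at most $m$. Let $\|p_k\|$ be the largest modulus of its coefficients. Its constant term and the choice of $m$ give
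\[
\|p_k\|\geq\kappa_0|k|^{-\tau_0}\quad\mbox{and}\quad\|p_k\|\geq c\,\varepsilon^{2m}|\pi k|,
\]
with $c>0$ independent of $k$ and $\varepsilon$. By \eqref{eq:Omega} and the second inequality,
\[
\big\|\langle k,\hat\Omega(\cdot,\varepsilon)\rangle-p_k\big\|_{C^m(\mathcal Q)}\leq C|\varepsilon|\,\|p_k\|.
\]
Thus $\varphi_k=\langle k,\hat\Omega\rangle/\|p_k\|$ is $C^m$-close to the compact set of polynomials of degree at most $m$ and norm one, uniformly in $k$. It follows that on each ball of a fixed small radius, some directional derivative of $\varphi_k$ of order between $0$ and $m$ is bounded away from zero by a fixed constant. If a function of one variable satisfies $|\varphi^{(l)}|\geq c$ on an interval, with $l\geq1$, then the set $|\varphi|\leq\eta$ has measure at most $C_l(\eta/c)^{1/l}$ \cite{Py}. By Fubini's theorem, the set $\{\xi\in\mathcal Q:|\varphi_k|\leq\eta\}$ has measure at most $C\eta^{1/m}$. Therefore
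\[
\operatorname{meas}\{\xi\in\mathcal Q:\ |\langle k,\hat\Omega(\xi,\varepsilon)\rangle|<\kappa|k|^{-\tau}\}\leq C|k|^{(\tau_0-\tau)/m}=C|k|^{-n-1}.
\]
These bounds are summable over $k$. For each fixed $k$ the set on the left is empty when $\varepsilon$ is small, because $\hat\Omega\to\omega$. So the total measure tends to $0$, as claimed.

The map $(\theta,\xi)\mapsto Z(\theta,\hat\Omega(\xi,\varepsilon),\xi,\varepsilon)$ tends to the identity in the $C^1$ topology. Hence the invariant tori of the rescaled Hamiltonian cover $\T^n\times[a,1]^n$ up to a set whose measure tends to $0$ with $\varepsilon$. As $a\to0$, the sets $\T^n\times[a,1]^n$ exhaust the unit ball of $\R^{2n}$ up to a null set. Undoing the rescaling, we conclude that the proportion of the ball of radius $\varepsilon$ covered by invariant tori of $H$ tends to $1$.
\end{proof}

\begin{thebibliography}{99999}

\bibitem[AK]{AK} D. V. Anosov, A. B. Katok, {\it New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

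\bibitem[Ba]{Ba} A. Baker, {\it Transcendental Number Theory}, Cambridge University Press, 1975.

\bibitem[Be]{Be} P. Berger, {\it Analytic pseudo-rotations II: a principle for spheres, disks and annuli}, preprint, 2024.

\bibitem[Bi]{Bi} G. D. Birkhoff, {\it Dynamical Systems}, Amer. Math. Soc. Colloq. Publ. 9, 1927.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, {\it Real Algebraic Geometry}, Springer, 1998.

\bibitem[BF]{BF} A. Bounemoura, G. Farr\'e, {\it Positive measure of effective quasi-periodic motion near a Diophantine torus}, Ann. Henri Poincar\'e 24 (2023).

\bibitem[BHS]{BHS} H. W. Broer, G. B. Huitema, M. B. Sevryuk, {\it Quasi-Periodic Motions in Families of Dynamical Systems}, Lecture Notes in Math. 1645, Springer, 1996.

\bibitem[BHT]{BHT} H. W. Broer, G. B. Huitema, F. Takens, {\it Unfoldings of quasi-periodic tori}, Mem. Amer. Math. Soc. 83 (1990), no. 421.

\bibitem[Brj]{Brj} A. D. Brjuno, {\it Analytical form of differential equations}, Trans. Moscow Math. Soc. 25 (1971), 131--288; 26 (1972), 199--239.

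\bibitem[CD]{CD} C. J. Christopher, J. Devlin, {\it Isochronous centers in planar polynomial systems}, SIAM J. Math. Anal. 28 (1997), 162--177.

\bibitem[DK]{DK} J. J. Duistermaat, W. van der Kallen, {\it Constant terms in powers of a Laurent polynomial}, Indag. Math. 9 (1998), 221--231.

\bibitem[DLZ]{DLZ} D. Dudko, Y. Luo, R. Zhang, {\it Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, {\tt arXiv:2610.37468}.

\bibitem[EFK]{EFK} L. H. Eliasson, B. Fayad, R. Krikorian, {\it KAM-tori near an analytic elliptic fixed point}, Regul. Chaotic Dyn. 18 (2013), 801--831.

\bibitem[FK]{FK} B. Fayad, R. Krikorian, {\it Some questions around quasi-periodic dynamics}, Proceedings of the ICM, Rio de Janeiro, 2018, Vol. III.

\bibitem[FLRT]{FLRT} T. Firsova, M. Lyubich, R. Radu, R. Tanase, {\it Hedgehogs for neutral dissipative germs of holomorphic diffeomorphisms of $(\C^2,0)$}, {\tt arXiv:1611.09342}.

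\bibitem[FM]{FM} S. Friedland, J. Milnor, {\it Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[Ga]{Ga} M. Garay, {\it The Herman invariant tori conjecture}, preprint, 2012.

\bibitem[GGMM]{GGMM} A. Gasull, A. Guillamon, V. Ma\~nosa, F. Ma\~nosas, {\it The period function for Hamiltonian systems with homogeneous nonlinearities}, J. Differential Equations 139 (1997), 237--260.

\bibitem[Go]{Go} X. Gong, {\it Existence of divergent Birkhoff normal forms of Hamiltonian functions}, Illinois J. Math. 56 (2012), 85--94.

\bibitem[H]{H} M. Herman, {\it Some open problems in dynamical systems}, Proceedings of the ICM, Berlin, 1998, Vol. II, 797--808.

\bibitem[LRT]{LRT} M. Lyubich, R. Radu, R. Tanase, {\it Hedgehogs in higher dimensions and their applications}, {\tt arXiv:1611.09840}.

\bibitem[M1]{M2} J. Moser, {\it On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962), 1--20.

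\bibitem[M2]{M3} J. Moser, {\it Convergent series expansions for quasi-periodic motions}, Math. Ann. 169 (1967), 136--176.

\bibitem[PM1]{PM1} R. P\'erez-Marco, {\it Fixed points and circle maps}, Acta Math. 179 (1997), 243--294.

\bibitem[PM2]{PM2} R. P\'erez-Marco, {\it Convergence or generic divergence of the Birkhoff normal form}, Ann. of Math. 157 (2003), 557--574.

\bibitem[P\"o]{Po} J. P\"oschel, {\it Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem[Py]{Py} A. S. Pyartli, {\it Diophantine approximations on submanifolds of Euclidean space}, Funct. Anal. Appl. 3 (1969), 303--306.

\bibitem[R1]{R1} H. R\"ussmann, {\it \"Uber die Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung}, Math. Ann. 169 (1967), 55--72.

\bibitem[R2]{R2} H. R\"ussmann, {\it Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition}, Ergodic Theory Dynam. Systems 22 (2002), 1551--1573.

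\bibitem[SM]{SM} C. L. Siegel, J. K. Moser, {\it Lectures on Celestial Mechanics}, Springer, 1971.

\bibitem[Y]{Y} J.-C. Yoccoz, {\it Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).

\end{thebibliography}
\end{document}
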